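# Random quadrangulations with bounded curvature converge to the Brownian sphere

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study random quadrangulations of the sphere whose discrete Gaussian curvature is bounded, that is, whose vertex degrees are bounded. We prove that for every sufficiently large $D$, a uniform quadrangulation with $n$ faces and maximal degree at most $D$, with distances scaled by $n^{-1/4}$, converges in the Gromov–Hausdorff sense to a multiple of the Brownian sphere. The same holds for quadrangulations weighted by $\exp(-\beta\sum_vK(v)^2)$ with $\beta>0$ small. The main new tool is a random contraction which turns the hard constraint into an exact positive perturbation of the unconstrained model.

**Contents.** 1 Introduction · 2 Preliminaries · 3 Combinatorial relation for bounded curvature · 4 Control of the polymers · 5 Control of distances · 6 Transferring to a fixed number of faces

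## 1 Introduction

Liouville quantum gravity (LQG), which originates in the work of Polyakov [Pol], is expected to describe large random planar maps independently of the local rules used to build them. For $\gamma=\sqrt{8/3}$ the LQG sphere is isometric to the Brownian sphere [MS], which Le Gall [LG] and Miermont [Mie] obtained as the limit of uniform quadrangulations.

The same limit is known for many other models. These include bipartite maps with prescribed face degrees [Mar], simple triangulations and quadrangulations [AA], quadrangulations without pendant vertices [BL], duals of triangulations [CLG] and cubic planar graphs [AFL]. For recent results at other values of $\gamma$, see [HY, OAI]. In each of these models, the vertex degrees or the face degrees are unbounded. To our knowledge, convergence to the Brownian sphere has not been proved for any family of maps in which both are bounded.

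This is a question about curvature. Contreras Hip and Gwynne [CG] defined the Gaussian curvature of LQG, which is a generalized function. They conjectured that it is the limit of the discrete curvature for all maps in the LQG universality class. One can then ask whether this class contains the maps whose curvature is bounded or penalized, or whether such a restriction changes the large-scale geometry.

In physics this is the problem of $R^2$ gravity. Kazakov, Staudacher and Wynter [KSW] solved a special family of curvature weights by a non-rigorous character expansion. They found the counting exponent of pure gravity at every finite coupling, and they raised the question of universality. We answer the question at the level of the metric, for all sufficiently mild bounds and penalties.

### 1.1 Discrete curvature

Let $M$ be a quadrangulation of the sphere, with multiple edges allowed. If each face is viewed as a unit square, the curvature at a vertex is the angle defect
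$$K_M(v)=\frac\pi2\,(4-\deg v),$$
as in [CG, Section 1.2]. A bound on $|K_M|$ is therefore a bound on the degrees.

Given $w:\mathbb N\to[0,1]$, let $M_n$ be a rooted quadrangulation with $n$ faces, sampled with probability proportional to $\prod_vw(\deg v)$. We write $\mathcal VM$, $\mathcal EM$ and $d_M$ for the vertex set, the edge set and the graph distance of a map $M$.

### 1.2 Main results

**Theorem 1.1.** *There exist $\varepsilon>0$ and $D_0<\infty$ with the following property. Let $w:\mathbb N\to[0,1]$ satisfy $w(d)\ge e^{-\varepsilon d}$ for $d\le D_0$. Then there is a constant $c(w)\in(0,\infty)$ such that*
$$\big(\mathcal VM_n,\ c(w)\,n^{-1/4}d_{M_n}\big)$$
*converges in law to the Brownian sphere, in the Gromov–Hausdorff topology.*

The weights of the degrees above $D_0$ are arbitrary in $[0,1]$, and in particular they may vanish.

**Corollary 1.2.** *The conclusion of Theorem 1.1 holds for*

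1. *uniform quadrangulations with $n$ faces and maximal degree at most $D$, for each $D\ge D_0$;*
2. *quadrangulations with $n$ faces weighted by $\exp(-\beta\sum_vK_M(v)^2)$, for each sufficiently small $\beta>0$.*

Our $D_0$ is not explicit, and we do not reach small bounds such as $D=5$. We also do not prove the conjecture of [CG], which concerns the curvature field in an embedding.

A standard way to treat an interaction is to mark the places where it acts, and to show that the unmarked part, the gasket, is a Boltzmann map [LGM, BBG]. This cannot work directly here. A Boltzmann map has arbitrarily large degrees, so it is not a submap of a map with bounded degrees.

We find the Boltzmann map inside a quotient of $M_n$ instead. In Section 3 we collapse a sparse random set of diagonals. A vertex of degree $d$ in the quotient can be split back into vertices of degree at most $D_0$ using $O(d/D_0)$ diagonals, so its weight is at least $e^{-\varepsilon d}$. Since the sum of the degrees is fixed, this lower bound can be normalized to $1$, and the excess is a positive perturbation. Extracting a product measure in this way is reminiscent of [LSS].

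In Section 4 we show that the quotient has a unique large gasket, which is critical. The argument follows the pattern of the core decompositions in [BFSS]. In Section 5 we show that distances in $M_n$ are asymptotically a constant times distances in this gasket. We borrow from Curien and Le Gall [CLG] the idea of using subadditivity in the radial direction; see also [Leh]. Their skeleton decomposition is not available for our gasket, so we use rows of slices in the sense of [BG]. Collapsing changes the number of faces, and Section 6 restores the exact size.

## 2 Preliminaries

We write $|M|$ for the number of faces of $M$, not counting a boundary face. In sums over unrooted objects, each term is divided by the order of the automorphism group.

A sequence indexed by $m$ is *negligible* if it is $O(m^{-A})$ for every $A$. A property holds *overwhelmingly* if it fails on a set of negligible measure. Up to the end of the proof of Proposition 4.3, the constants $C,c$ do not depend on $\varepsilon$ or $w$. After that, $\varepsilon$ and $w$ are fixed.

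### 2.1 Boltzmann maps

Let $q=(q_k)_{k\ge1}$ be nonnegative. Let $\mathsf W_p(q)$ be the total weight of the rooted bipartite maps with boundary length $2p$, where an inner face of degree $2k$ has weight $q_k$ and $\mathsf W_0=1$. Put
$$f_q(x)=\sum_k\binom{2k-1}{k}q_kx^k .$$

We use the following facts; see [Cur, Chapter 3]. The series $\mathsf W_1(q)$ is finite exactly when the equation $x=1+f_q(x)$ has a positive solution. In this case $q$ is called admissible, and the smallest solution $R$ satisfies $f_q'(R)\le1$. With a weight $u$ per unmarked vertex, pointed maps have total weight $\binom{2p}pR_u^p$, where $R_u=u+f_q(R_u)$. Integrating over $u\in[0,1]$ gives
$$\mathsf W_p(q)=\Theta_p(R,q):=\binom{2p}p\int_0^Rx^p\big(1-f_q'(x)\big)\,dx,\qquad \partial_{q_k}\mathsf W_p\le(4R)^{p+k}.\tag{2.1}$$

Let $\mathbf e_k=1_{k=2}$. Critical quadrangulations correspond to $q=\mathbf e/12$ and $R=2$, and their disk function is
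$$W_p^0=\binom{2p}p\frac{2^{p+1}}{(p+1)(p+2)}\asymp 8^p(p+1)^{-5/2},\qquad W^0_p\le 8W^0_{p-1}.$$
If $q$ is admissible and $q_2\ge t$, then $f_q'(x)\ge6tx$. Hence (2.1) gives
$$R\le\frac1{6t},\qquad \mathsf W_p(q)\le(12t)^{-p-1}W_p^0.\tag{2.2}$$

### 2.2 Labelled forests

We use the bijection of [BDG, JS] in the form given in [Mar, Section 2.1].

A *labelled tree* is a plane tree whose nodes carry integer labels $\ell$ subject to the following rule. If $u_0$ has children $u_1,\dots,u_k$, then $\ell(u_j)\ge\ell(u_{j-1})-1$ for all $j$, and $\ell(u_k)=\ell(u_0)$. There are $\binom{2k-1}k$ choices for these labels. Nodes are listed in depth-first order. We write $[u]$ for the last leaf descending from $u$, which has the same label as $u$.

A *forest* is a sequence of labelled trees in which the label drops by at most one from each node to the next. It is either finite and read cyclically, or it ends with a *tail*: an infinite sequence of one-node trees whose labels decrease by one. The successor $s(u)$ is the next node with label $\ell(u)-1$. In the cyclic case, the nodes of minimal label have as successor an extra vertex $x_\star$. Thus $s^i(u)$ is the first node from $u$ on whose label is $\ell(u)-i$.

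A forest defines a planar map $G$. Its vertices are the leaves, together with $x_\star$ in the cyclic case, and each node $u$ gives an edge from $[u]$ to $[s(u)]$. A node $u_0$ with $k$ children gives a face of degree $2k$. For each $j\le k$, this face contains the edge of the node just before $u_j$, and the chain of successor edges from $u_j$ down to the same endpoint. Its corners are therefore at the vertices
$$[s^i(u_j)],\qquad 1\le j\le k,\quad 0\le i\le\ell(u_j)-\ell(u_{j-1})+1.\tag{2.3}$$
There is one more face, the *outer face*, formed in the same way between consecutive trees. In the non-cyclic case it also contains all the iterated successors of the first node.

For a single cyclic tree with root label $0$ and at least two nodes, the outer face is a digon, which we close. This gives a bijection with bipartite maps having a distinguished edge and a distinguished vertex $x_\star$. Moreover $d_G([u],x_\star)=\ell(u)-\min\ell+1$.

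### 2.3 The Brownian sphere

**Theorem 2.1** ([Mar, Theorem 1.2], case $\varrho=0$). *Let $G_n$ be uniform among the rooted bipartite maps with a prescribed sequence of face degrees $2k_f$, and put $\sigma_n^2=\sum_fk_f(k_f-1)$. Suppose that $\max_fk_f=o(\sigma_n)$. Then $\mathcal VG_n$, with the metric $(3/(2\sigma_n))^{1/2}d_{G_n}$ and the uniform measure, converges in law to the Brownian sphere in the Gromov–Hausdorff–Prokhorov topology.*

The Brownian sphere is homeomorphic to $\mathbb S^2$ [LGP], and its measure has full support.

## 3 Combinatorial relation for bounded curvature

Let $\varepsilon>0$ be small. Fix an integer $B\ge1/\varepsilon$ such that $(\varepsilon^2/20)^{1/(2B)}\ge e^{-\varepsilon}$, and set $D_0=6B+7$. For $w$ as in Theorem 1.1, we can write
$$w(d)e^{\varepsilon d}=1_{d\le D_0}+\bar w(d),\qquad 0\le\bar w(d)\le\varepsilon d\,e^{\varepsilon d}.\tag{3.1}$$

### 3.1 Collapsing diagonals

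Let $Q$ be a quadrangulation and let $Q^*$ be its four-valent dual. We identify each vertex $v$ of $Q$ with a face of $Q^*$.

A *diagram* at $v$ is a set of $X_v$ disjoint chords of this face, up to isotopy, whose endpoints are distinct interior points of edges. The chords cut the face into *pieces*. A *shuffle* on an edge of $Q^*$ is an interleaving of the endpoints which come from its two sides.

Given a diagram at every vertex and a shuffle on every edge, pinch each chord to a point. The result is a four-valent map, dual to a quadrangulation $M$ with the following properties.

- We have $|M|=|Q|+X$, where $X=\sum_vX_v$. The vertices of $M$ are the pieces.
- The endpoints cut each edge of $Q^*$ into segments. Each segment gives an edge of $M$ between the pieces on its two sides.
- Two pieces separated by a chord are opposite corners of a face of $M$, so they are within distance $2$.
- The degree of a piece is the sum of three numbers: its corners of $Q$, its bounding chords, and the endpoints that meet its boundary from the other side.

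A *state* $\sigma_v$ consists of a diagram at $v$, a set of flagged pieces, and a set of $I_v$ *loops*. Here a loop is a diagonal of a face of $Q$ with both ends at $v$. The chords and loops define a connected multigraph on the pieces of $v$. Let $\vartheta_v$ be its number of spanning trees, and put
$$\mathfrak m_v(\sigma_v)=e^{\varepsilon\deg v}\,y^{X_v}\,\varepsilon^{2I_v}/\vartheta_v .$$
For a piece $x$, put $\omega(x)=\bar w(\deg x)$ if $x$ is flagged, and $\omega(x)=1_{\deg x\le D_0}$ otherwise.

A *configuration* is a quadrangulation $Q$ together with states and shuffles. Its weight is
$$t^{|Q|}\prod_{v\in\mathcal VQ}\mathfrak m_v(\sigma_v)\prod_{x\in\mathcal VM}\omega(x).\tag{3.2}$$

**Lemma 3.1.** *Suppose that $y=\varepsilon^2e^{4\varepsilon}t$. The configurations which produce a given $M$ with $n$ faces have total weight*
$$\big(te^{8\varepsilon}(1+2\varepsilon^2)\big)^n\,\big(1+O((2\varepsilon^2)^n)\big)\prod_{x\in\mathcal VM}w(\deg x).$$

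*Proof.* Select at most one diagonal in each face of $M$, and choose a spanning tree in each connected component of the selected diagonals. At each vertex of $M^*$ that carries a tree diagonal, smooth the crossing so as to merge the two faces joined by that diagonal, and leave a chord in its place.

Each smoothing merges two distinct faces, so the curves remain connected. Unless all the crossings are smoothed, we obtain a map $Q^*$ with diagrams and shuffles. The other selected diagonals become loops. This operation is inverse to pinching, because by planarity the two diagonals of a face cannot both be loops.

Now sum (3.2) over the flags and use (3.1). Since the degrees in $Q$ and $M$ sum to $4|Q|$ and $4n$, we get
$$(te^{8\varepsilon})^n\prod_x w(\deg x)\cdot\varepsilon^{2\#\{\text{selected diagonals}\}}\prod_v\vartheta_v^{-1}.$$
The sum over spanning trees cancels the last product. The sum over selections is $(1+2\varepsilon^2)^n$. The excluded terms, in which every crossing is smoothed, contribute at most $(2\varepsilon^2)^n$ to it. ∎

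### 3.2 Polymers

We define a probability measure $\pi_v$ on the states of a vertex of degree $d$. Number its edges $1,\dots,d$ cyclically from a uniform starting point. For $1\le j\le d/(2B)$, join edge $jB$ to edge $d+1-jB$ by a *parallel* chord. With probability $\varepsilon^2/20$, add an *optional* chord with both ends on edge $1$. There are no loops or flags.

Assume from now on that $y\in[\varepsilon^2/20,\varepsilon^2/5]$. By the choice of $B$,
$$\nu_v:=\mathfrak m_v-\pi_v\ge0 .$$
We expand $\prod_v(\pi_v+\nu_v)$ in (3.2). A vertex is *plain* if it takes the factor $\pi_v$, and *excited* if it takes the factor $\nu_v$.

Call a shuffle *standard* if the endpoints from each side lie in the half of the edge which is met first when going counterclockwise around that side's face. A vertex is *marked* if it is excited, or if one of its edges has a nonstandard shuffle. Let $A$ be the set of marked vertices. The vertices within distance $2$ of $A$ are called *revealed*.

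The *support* of $v$ is the union of the boundaries of the faces of $Q^*$ which correspond to the vertices within distance $2$ of $v$. A *polymer* $P$ is a connected component of the union of the supports of the marked vertices. We record it as a planar map, together with its marks and its *legs*. The legs are the half-edges of $Q^*$ attached to $P$ that do not belong to edges of $P$. We write $|P|$ for the number of vertices of $Q^*$ in $P$, and $X(P)$ for the number of chords at its marked vertices.

**Lemma 3.2.** *The total weight of the configurations with given $(Q,A)$ is $t^{|Q|}\prod_Pz(P)$, where $z(P)\ge0$ depends only on $P$. Given $(Q,A)$, the data of the different polymers and the states of the unrevealed vertices are independent, and the latter have the laws $\pi_v$.*

*Let $\hat z(P)$ be the sum of the absolute values of the terms of $z(P)$, each multiplied by $e^{X(P)}$. For all complex $y$ with $|y|\le\varepsilon^2$,*
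$$\hat z(P)\le\prod_{v\text{ marked in }P}C\sqrt\varepsilon\,e^{C\sqrt\varepsilon\deg v}.\tag{3.3}$$

*Proof.* Suppose that $v$ and all its neighbours are plain. A piece of $v$ has at most $2B$ corners and at most $3$ chords. It meets at most $2B+2$ edges, and each of these has at most two endpoints from the other side. Its degree is therefore at most $D_0$, and $\omega=1$.

So $\omega$ can differ from $1$ only at vertices within distance $1$ of $A$, where it depends only on revealed vertices. The shuffles can be nonstandard only between marked vertices. Distinct polymers have disjoint sets of revealed vertices. This proves the factorization.

For (3.3), fix the states of the unmarked vertices. A marked vertex with the empty state must be excited. Its factor is then $e^{\varepsilon d}-\pi_v(\emptyset)\le\varepsilon^2+\varepsilon de^{\varepsilon d}$, which satisfies the required bound.

Every other marked vertex has a chord, a loop or a flag. We extract a factor $\sqrt\varepsilon$ for each such vertex, at the price of multiplying the weight of every chord, loop and flag by $\varepsilon^{-1/2}$. We also bound $\pi_v+|\nu_v|$ by three times the value of $\mathfrak m_v$ at $y=\varepsilon^2$. The remaining sums are bounded as follows.

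- The pieces of the marked vertices have total degree at most $\sum_{v\in A}(3\deg v+4X_v)$. By (3.1), the sum over flags is at most the exponential of $2\sqrt\varepsilon$ times this number.
- There are at most $\prod_{v\in A}4^{X_v}$ choices of shuffles.
- The loops at a vertex of degree $d$ contribute at most $(1+\varepsilon^{3/2})^d$.
- The diagrams at this vertex contribute at most $\sum_X4^X\binom{2X+d-1}{2X}(C\varepsilon^{3/2})^X\le(1-C'\varepsilon^{3/4})^{-d}$.

Together these give (3.3). ∎

### 3.3 Gaskets

Each face $f$ of a polymer $P$ contains an even number $2p(f)$ of legs, and $\sum_fp(f)\le2|P|$. The part of $Q^*$ inside $f$ is dual to a quadrangulation with boundary length $2p(f)$. Let $W_p(t)$ be the total weight of such quadrangulations with boundary length $2p$, with marks whose supports avoid the boundary face.

An edge of $Q$ is *free* if its dual is not an edge of a polymer. A *gasket* is a connected component of the free edges. The vertices of a gasket are unrevealed.

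The edges of $Q$ that lie inside a corner of a gasket are not free. Hence each face of a gasket is either a single quadrangle outside all polymers, or corresponds to a face of exactly one polymer. We call the content of this face its *filling*. By planarity, the polymers and gaskets form a tree under adjacency.

Decomposing along the gasket which contains the boundary gives
$$W(t)=\mathsf W(q(t)),\qquad q(t)=t\mathbf e+\Psi(t,W(t)),\qquad\Psi_k(t,W)=\sum_Pz(P)\,t^{|P|}\prod_{f\ne f_0}W_{p(f)}.\tag{3.4}$$
The sum is over polymers with a distinguished leg, which lies in a face $f_0$ with $2k$ legs. All these series have nonnegative coefficients.

## 4 Control of the polymers

### 4.1 Exponential moments

For a subgraph $\tau$ of $Q$, let $P(\tau)$ be the union of the supports of its vertices.

**Lemma 4.1.** *There is $\delta_0>0$ such that*
$$\sum_{(Q,\tau)}12^{-|Q|}e^{\delta_0|P(\tau)|}\le C^j ,$$
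*where the sum is over rooted quadrangulations with a subtree $\tau$ that has $j$ edges and contains the root edge.*

*Proof.* Sample a quadrangulation with boundary length $2p$ with probability $12^{-|Q|}/W^0_p$. Let $\mathcal N_i$ be the number of faces which have a vertex within distance $i$ of the boundary. We claim that $\mathbb Ee^{\theta\mathcal N_i}\le e^{C_i\theta p}$ for small $\theta>0$.

We use the peeling process of [Cur, Chapter 4]. Each step reveals either a new face or the gluing of two edges of a hole, and the holes are filled independently. Call a corner of a hole *active* if it lies at a boundary vertex, and always peel an edge next to an active corner.

The number of active corners never increases. In a hole of perimeter $2p'$, the peeled edge is glued to its neighbour across the active corner with probability $W^0_{p'-1}/W^0_{p'}\ge1/8$, and this removes that corner. So $\mathcal N_0$ is dominated by a sum of $2p$ geometric variables.

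When no active corner remains, the holes have total half-perimeter at most $p+\mathcal N_0$. Moreover $\mathcal N_i\le\mathcal N_0+\sum_{\text{holes}}\mathcal N_{i-1}$. The claim follows by induction on $i$.

Cutting $Q$ along $\tau$ gives a quadrangulation with boundary length $2j$, for which $\mathcal N_2=|P(\tau)|$. There are at most $4^j$ shapes for $\tau$, and $W_j^0\le8^j$. The lemma follows. ∎

Put $\delta=\delta_0/20$ and
$$\mathcal W(P)=12^{-|P|}e^{10\delta|P|}\prod_fW^0_{p(f)} .$$
For a path $\gamma$ in $Q$, let $P_\gamma$ be the union of $P(\gamma)$ and the polymers that meet it.

**Lemma 4.2.** *(a) The sum $\sum_P\hat z(P)\mathcal W(P)$ over all polymers tends to $0$ as $\varepsilon\to0$.*

*(b) For small $\varepsilon$, the sum of $\mathcal W(P_\gamma)\prod_{P\subset P_\gamma}\hat z(P)$ over all shapes $(\gamma,P_\gamma)$, with $\gamma$ self-avoiding of length $j\ge1$, is at most $C^j$.*

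*Proof.* Fill the faces of $P$ or $P_\gamma$ with unmarked quadrangulations. Both sums become sums over $Q$ with weight $12^{-|Q|}$. In (a), we root $Q$ at an edge leaving a marked vertex.

Two vertices whose supports meet are within distance $6$. In (a), the marked set $A$ therefore lies in a subtree with $j'\le6|A|$ edges which contains the root edge. In (b), $A$ and $\gamma$ lie in such a subtree with $j'\le j+6|A|$ edges.

Given the subtree, there are at most $(j'+1)2^{j'+1}$ choices for $A$ and $\gamma$. Also $\sum_{v\in A}\deg v\le4|P(\tau)|$. By (3.3) and Lemma 4.1, the two sums are at most
$$\sum_{j'\ge1}C^{j'}(C\sqrt\varepsilon)^{j'/6}\qquad\text{and}\qquad\sum_{j'\ge j}C^{j'}(C\sqrt\varepsilon)^{(j'-j)/6}.$$
This proves both claims. ∎

### 4.2 Criticality

We use the norms
$$\|q\|=\sum_k|q_k|(8e^\delta)^k,\qquad\|W\|=\sup_{p\ge1}\frac{|W_p|}{e^{\delta p}W^0_p}.$$
By Lemma 4.2(a), $\Psi$ is analytic on the domain $\{|t|<e^\delta/12,\ \|W\|<1,\ |y|<\varepsilon^2\}$. It satisfies $\|\Psi\|\le\kappa$ there, where $\kappa\to0$ as $\varepsilon\to0$. This remains true if every $z(P)$ is multiplied by $e^{\delta|P|}$.

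Let $t_c=t_c(y)$ be the radius of convergence of $W_1$. Let $R(t)$ be the value of $R$ for the sequence $q(t)$, and put $R_c=R(t_c)$.

**Proposition 4.3.** *For small $\varepsilon$, the following hold.*

1. *We have $(1-\kappa)/12\le t_c\le1/12$, and $t_c$ is analytic in $y$.*
2. *We have $\|W(t_c)\|<1$, $R_c\le2e^{\delta/4}$ and $f'_{q(t_c)}(R_c)=1$.*
3. *The functions $R,q,W$ extend analytically past every point of $\{|t|=t_c\}$ except $t_c$. Near $t_c$ they are analytic in $\sqrt{1-t/t_c}$. The linear term in this variable is nonzero for $R$, and vanishes for $q$ and $W$.*

*Proof. Step 1: a priori bounds.* Let $t_1=(1-\kappa)/12$. If $W\ge0$ and $\|W\|<1$, then $q=t_1\mathbf e+\Psi(t_1,W)$ satisfies $f_q(2)\le12t_1+\kappa=1$. So $q$ is admissible, and $\|\mathsf W(q)\|\le e^{-\delta/2}$ by (2.2). Induction on the number of nested polymers gives $t_c\ge t_1$. The unmarked maps show that $t_c\le1/12$.

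For $t_1\le t<t_c$, the sequence $q(t)$ is admissible. So (2.2) gives $\|W(t)\|\le e^{-\delta/2}$ and $R(t)\le2e^{\delta/4}$. By positivity of the coefficients, these bounds hold in absolute value for all complex $|t|\le t_c$. At these points, Cauchy's estimates give $\|D_W\Psi\|\le C\kappa$.

*Step 2: continuation.* For $|R|<2e^{\delta/2}$, the function $\Theta$ of (2.1) is analytic and affine in $q$, with $\|\partial_q\Theta\|\le C$. Its derivative $\partial_R\Theta$ is $1-f_q'(R)$ times a vector of bounded norm.

Fix $|t_0|\le t_c$. Near $(t_0,R(t_0),q(t_0))$, the implicit function theorem solves $q=t\mathbf e+\Psi(t,\Theta(R,q))$ in the form $q=\hat q(t,R)$, and
$$\partial_R\hat q=O(\kappa)\,\big(1-f'_{\hat q}(R)\big).$$
The remaining equation is $\Gamma(t,R):=R-1-f_{\hat q}(R)=0$, for which
$$\partial_R\Gamma=(1+O(\kappa))\big(1-f'_{\hat q}(R)\big).$$
So $R,q,W$ extend past $t_0$ unless $f'_{q(t_0)}(R(t_0))=1$.

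The left side of this last equation is a power series in $t_0$ with nonnegative coefficients and a positive linear term. It is at most $1$ at $t_c$. Hence only $t_0=t_c$ can be singular. By Pringsheim's theorem it is singular, which completes (2).

*Step 3: the critical point.* By (2), $6t_cR_c=1-O(\kappa)$. So $(t_c,R_c,q(t_c))$ is within $O(\kappa)$ of $(1/12,2,\mathbf e/12)$. On a fixed neighbourhood of this point, $\hat q$ is the fixed point of a contraction and
$$\Gamma=R-1-3tR^2+O(\kappa).$$
The system $\Gamma=\partial_R\Gamma=0$ therefore has a unique solution there, at which $\partial_t\Gamma$ and $\partial_R^2\Gamma$ are nonzero. This gives the analyticity of $t_c(y)$ and the square-root expansion of $R$. Both $\partial_R\hat q$ and $\partial_R\Theta$ vanish at the critical point, so $q$ and $W$ have no square-root term. ∎

By the intermediate value theorem, we can now **fix $y$ such that $y=\varepsilon^2e^{4\varepsilon}t_c(y)$**. Let $\mathbb U$ be the measure (3.2) on unrooted configurations at $t=t_c$. We write
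$$N=|Q|,\qquad N'=|M|=N+X.$$
By Lemma 3.1, the law of the unrooted map $M_n$ is within $o(1)$ in total variation of the law of $M$ under $\mathbb U(\,\cdot\mid N'=n)$.

We also define a probability measure $\mathbb P$ on labelled trees $T$ with root label $0$. Each node is a leaf with probability $1/R_c$. It has $k$ children with probability $\binom{2k-1}kq_k(t_c)R_c^{k-1}$. In the second case, the labels of the children are uniform, and the node carries a filling of perimeter $2k$ sampled according to its weight. The filling includes the data of its interior vertices.

This Galton–Watson tree is critical by Proposition 4.3(2). The offspring numbers, and the sizes of the outer polymers of the fillings, have exponential tails.

The tree codes a gasket $G$. Giving the vertices of $G$ states with the laws $\pi_v$, we obtain a configuration. For any nonnegative function $\Phi$ of a configuration and one of its gaskets, Section 2.2 gives
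$$\mathbb U\Big[\sum_G\Phi\Big]=R_c\,\mathbb E\Big[\frac{\Phi}{|\mathcal EG|\,|\mathcal VG|};\,N\ge1\Big].\tag{4.1}$$
In particular, on $\{N\le m\}$, negligible sets for $\mathbb U$ and for $\mathbb P$ correspond to each other.

The transfer theorem [FS, Chapter VI] applies equally to functions with values in a Banach space. It gives
$$\mathbb P(N=m)\sim cm^{-3/2},\qquad t_c^l\big(\|[t^l]q\|+\|[t^l]W\|\big)\le Cl^{-5/2}.\tag{4.2}$$

We will need one more consequence. If $N_1,N_2,\dots$ are independent copies of $N$, then
$$\mathbb P(N_1+\dots+N_j=l)\le C\min\big(j^{-2},\,j\,l^{-3/2}\big).\tag{4.3}$$
Indeed, the generating function of $N$ is $\varphi(z)=R(t_cz)/R_c$. It satisfies $|\varphi(e^{i\theta})|\le e^{-c\sqrt{|\theta|}}$ for $|\theta|\le\pi$, which gives the first bound by Fourier inversion. It also satisfies $|\varphi|\le1$ on a $\Delta$-domain. There $|\varphi^j-1|\le Cj|1-z|^{1/2}$, which gives the second bound.

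Finally, we write $\mathbb P_m=\mathbb P(\,\cdot\mid N=m)$.

### 4.3 The main gasket

Let $(k_i,\xi_i)$ be the offspring number and the filling size of the $i$th node, with $\xi_i=0$ for leaves. Put $\mu=\mathbb E\xi_1$ and $\sigma_0^2=\mathbb E[k_1(k_1-1)]$.

We call a gasket $G$ of a configuration with $N=m$ *regular* if:

- all its fillings have size at most $m^{0.95}$;
- the numbers $|\mathcal EG|$, $|\mathcal VG|$ and $\sum_fk_f(k_f-1)$ are within $m^{0.99}$ of $m/\mu$, $m/(\mu R_c)$ and $\sigma_0^2m/\mu$ respectively.

For large $m$, a configuration has at most one regular gasket.

**Proposition 4.4.** *We have*
$$\mathbb P(N=m,\ G\text{ is not regular})=O(m^{-1.8}),\qquad\mathbb U(N=m,\ \text{no gasket is regular})=O(m^{-3.7}).$$

*Proof.* The pairs $(k_i,\xi_i)$ form an initial segment of an i.i.d. sequence, and $|T|\le2N+1$. By (4.2),
$$\mathbb P(k_1=k,\ \xi_1=l)\le Ce^{-ck}l^{-5/2}.$$
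Let $b=m^{0.95}$, and call $\xi_i$ *large* if it exceeds $b$.

By Bernstein's inequality after truncation, the following holds overwhelmingly. For all $j\le2m+1$, the sums over $i\le j$ of $\xi_i1_{\xi_i\le b}$, $1_{k_i=0}$ and $k_i(k_i-1)$ are within $m^{0.98}$ of $j\mu$, $j/R_c$ and $j\sigma_0^2$. Outside a negligible set, an irregular $G$ therefore has a large filling.

By the cyclic lemma, a symmetric event intersected with $\{|T|=j\}$ has $1/j$ times the probability that it holds for $j$ i.i.d. pairs with $\sum k_i=j-1$. The condition $N=m$ determines the value of one large $\xi_i$ from the others. Using also the bound $Cj^{-1/2}$ for the point probabilities of $\sum k_i$, we get
$$\begin{aligned}\mathbb P(|T|=j,\ N=m,\ \text{some filling is large})&\le Cb^{-5/2}j^{-1/2},\\ \mathbb P(|T|=j,\ N=m,\ \text{two fillings are large})&\le Cjb^{-4}.\end{aligned}\tag{4.4}$$
Summing the first bound over $j\le 2m+1$ gives $O(m^{-1.875})$, which proves the first claim.

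For the second claim, the tree of polymers and gaskets has a centroid, that is, a node all of whose branches contain at most $m/2$ quadrangles.

Suppose that the centroid is a polymer $P$. By Lemma 4.2(a), we may assume that $|P|\le\log^2m$. Then two faces of $P$ contain at least $m/\log^3m$ quadrangles each. Apply (4.2) pointwise to one of them and in summed form to the other. The total weight is at most $m^{-5/2-3/2+o(1)}$.

Suppose that the centroid is an irregular gasket, and use (4.1). For $j=|T|\ge m^{0.1}$ we have overwhelmingly $|\mathcal EG||\mathcal VG|\ge cj^2$. For smaller $j$ we use $|\mathcal EG||\mathcal VG|\ge cj$. There are two cases.

- If $j>m/(4\mu)$, the first bound in (4.4) gives a contribution $O(m^{-3.875})$.
- If $j\le m/(4\mu)$, the fillings that are not large contain fewer than $m/2$ quadrangles in total. So there are two large fillings, and the second bound gives $O\big((m^{0.1}+\log m)\,b^{-4}\big)=O(m^{-3.7})$.

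This proves the second claim. ∎

### 4.4 Estimates which hold overwhelmingly

Put $\alpha=-y\,t_c'(y)/t_c(y)\ge0$.

**Lemma 4.5.** *The following hold overwhelmingly, for both $\mathbb U$ and $\mathbb P$.*

*(a) On $\{N\le m\}$, we have $|X-\alpha N|\le\sqrt m\log^2m$.*

*(b) On $\{N=m\}$, at least $m/2$ vertices are unrevealed.*

*(c) On $\{N\le m\}$, every self-avoiding path $\gamma$ of $Q$ satisfies*
$$|P_\gamma|+\sum_{v\in\gamma}(\deg v+X_v)\le C(|\gamma|+\log^2m).$$
*Consequently, identifying each vertex with any one of its pieces,*
$$d_Q\le d_M\le C(d_Q+\log^2m),\qquad d_Q\le d_G\le C(d_Q+\log^2m)\ \text{ on each gasket }G.\tag{4.5}$$

*(d) On $\{N=m\}$, if $G$ is regular, then every vertex of $Q$ is within distance $m^{0.245}$ of $G$.*

*Proof.* (a) The total mass of $\mathbb U$ is bounded uniformly in $y$. This follows by rooting at a free edge or at a polymer. The weight (3.2) is proportional to $y^X$, so for small $|\theta|$,
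$$\mathbb U[e^{\theta X};N=j]\le C\big(t_c(y)/t_c(ye^\theta)\big)^j\le Ce^{\alpha\theta j+C\theta^2j}.$$
Now take $\theta=\pm m^{-1/2}$.

(b) Step 1 of Proposition 4.3 also applies to the weights $z(P)e^{\delta|P|}$. Hence
$$\mathbb U\big[e^{\delta\sum_P|P|};N=m\big]\le C(1-\kappa)^{-m}.$$
For small $\kappa$, it follows that $\sum_P|P|\le m/6$ overwhelmingly. A polymer has at most $3|P|$ faces, and so at most $3|P|$ revealed vertices.

(c) Each face $f$ of $P_\gamma$ is filled with total weight $W_{p(f)}(t_c)\le e^{\delta p(f)}W^0_{p(f)}$. By Lemma 4.2(b),
$$\mathbb U\Big[\sum_{|\gamma|=j}e^{\delta|P_\gamma|+X(P_\gamma)}\Big]\le C^j .$$
Plain vertices satisfy $X_v\le\deg v$, so Markov's inequality gives the first bound.

A path of $M$ projects to a path of $Q$. Conversely, a path $\gamma$ of $Q$ lifts to a path of length at most $|\gamma|+2\sum_{v\in\gamma} X_v$. A path that enters a filling can be rerouted along its boundary, whose length is at most $4|P|$ for the outer polymer $P$. This proves (4.5).

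(d) Let $q^{[j]}$ be the weight of the fillings which contain a chain of $j$ nested polymers. A union bound gives
$$q^{[j+1]}\le D_W\Psi\cdot D_q\mathsf W\cdot q^{[j]} .$$
By (2.1) and Step 1 of Proposition 4.3, this operator has norm less than $1/2$. So the nesting depth is overwhelmingly at most $\log^2m$.

Every gasket inside a filling of $G$ has at most $2m^{0.95}$ edges. Under $\mathbb P$, a tree of this size overwhelmingly has height at most $m^{0.48}$, by the sub-Gaussian height bound of [ADJ]. Up to that height, its labels are overwhelmingly at most $m^{0.243}$ in absolute value. This follows from a first moment bound, since the label increments along an ancestral line are centred and have exponential tails (see Section 5.1).

By (4.1), all these gaskets have diameter $O(m^{0.243})$. The polymers have diameter $O(\log^2m)$ by (c). Adding along a chain of nested polymers proves (d). ∎

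## 5 Control of distances

The main result of this section is the following.

**Proposition 5.1.** *There is $c_*\in(0,\infty)$ such that, in probability under $\mathbb P_m$,*
$$m^{-1/4}\max_{u,v\in\mathcal VG}\big|d_M(u,v)-c_*d_G(u,v)\big|\to0 .$$

Assuming this, we obtain the scaling limit when the size of the quotient is fixed.

**Corollary 5.2.** *Under $\mathbb P_m$, the space $(\mathcal VM,m^{-1/4}d_M)$ converges in law to a positive multiple of the Brownian sphere.*

*Proof.* Given its face degrees, $G$ is uniform. By Proposition 4.4 and Lemma 4.5(c), Theorem 2.1 applies to $G$ with $\sigma_n^2\sim\sigma_0^2m/\mu$. By Lemma 4.5(c) and (d), every vertex of $M$ is within distance $o(m^{1/4})$ of $G$. Proposition 5.1 then gives the result. ∎

An optional chord only adds a pendant vertex and doubles an edge. In this section we therefore omit the optional chords at the vertices of $G$.

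To generate the parallel chords, we attach an independent uniform variable to each corner of each quadrangle, as part of the fillings. A vertex of $G$ starts its numbering at the corner with the smallest variable. Its state is then a function of the faces around it.

### 5.1 Exit nodes

Fix a level $L$. An *exit node* is a node with label $L$ which has no strict ancestor with that label. Let $U_L$ be the set of nodes which are neither exit nodes nor descendants of exit nodes. *Pruning* at $L$ means replacing each exit node by a leaf.

Under $\mathbb P$, given the pruned tree, the subtrees of the exit nodes are independent copies of $T$ with labels shifted by $L$. We say that $L$ is *$r$-clean* if all the labels in $U_L$, apart from those on a tail, are at least $L-r$.

**Lemma 5.3.** *Let $L<0$, and let $Y_L$ be the number of exit nodes of $T$.*

1. *We have $\mathbb P(\min\ell\le-h)\le Ch^{-2}$ and $\mathbb EY_L\le1$.*
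2. *Consider the nodes which are the first on their ancestral line to have label at most $L-r$, with no ancestor of label $L$. Their expected number is at most $C/r$. Moreover $\mathbb P(L\text{ is not }r\text{-clean})\le Cr^{-3}$.*
3. *If $|L|\le H$, then $b$ independent trees have at least $b/4$ exit nodes in total, except with probability $e^{-cb/H^2}$.*

*Proof.* The mean number of children is $1$. So expected sums over ancestral lines are given by a random walk (the many-to-one formula). This walk is irreducible and has exponential tails. It is also symmetric, as one sees by reversing the label increments between siblings. Let $\varsigma^2$ be its variance.

(1) The bound on $\mathbb EY_L$ is immediate. Let $g(h)$ be the probability to be bounded. The tree survives for $\theta h^2$ generations with probability at most $C_\theta h^{-2}$.

Before that time, the expected number of first passages below $-h/2$ is at most $4\varsigma^2\theta$, by Kolmogorov's inequality. The passages that land below $-2h/3$ have exponentially small expected number. Hence
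$$g(h)\le C_\theta h^{-2}+4\varsigma^2\theta\,g(h/3).$$
Taking $36\varsigma^2\theta=1/2$ shows that $h^2g(h)$ is bounded.

(2) The potential kernel of the walk satisfies $\mathfrak a(x)=|x|/\varsigma^2+O(1)$, by its Fourier representation [Spi, §§28–29]. The function $\mathfrak a(x-L)-(x-L)/\varsigma^2+C$ is nonnegative and harmonic off $L$. It is bounded for $x\ge L$, and at least $cr$ for $x\le L-r$. Optional stopping gives the bound $C/r$.

Apply this with $r/3$ in place of $r$. The Green function of the walk killed at $L$ is at most $C(1+|x-L|)$ at $x$. So the first passages that land below $L-2r/3$ have exponentially small expected number. Each of the other passages has a descendant below $L-r$ with probability at most $Cr^{-2}$, by (1). This gives the second bound.

(3) Count only the exit nodes in the first $C_1H^2$ generations. For large $C_1$, their number has mean at least $1/2$. Splitting pairs at their last common ancestor shows that its second moment is at most $CH^2$. Now apply the exponential Chebyshev inequality, using $e^{-x}\le1-x+x^2/2$ for $x\ge0$. ∎

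### 5.2 Rows

Let $S_1,\dots,S_j$ be labelled trees with fillings, whose roots $o_i$ all have label $L$. Let $e_i=[o_i]$ be their last leaves. After each $S_i$, insert a *spike* of $r$ one-node trees with labels $L-1,\dots,L-r$. If the last spike is continued into a tail, we call the resulting forest a *row*. If the forest is read cyclically instead, we call it a *cyclic row*.

The vertices on the outer face are called *open*. By Section 2.2, they are the vertices $[s^i(o_{i'})]$ and $[s^i(e_{i'})]$ with $i\le r+1$. In a row, they also include the two *sides*, which are the vertices $[s^i(o_1)]$ and the vertices of the tail.

We insert the fillings in the map of the forest. We split each non-open vertex into its pieces, and we leave the open vertices unsplit. Paths have the following costs, for a parameter $\lambda$:

- a step along an edge costs $\lambda$ if it starts at an open vertex, and $1$ otherwise;
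- a step across a chord, between two pieces of the same vertex, costs $2$.

For the tree $T$ there are no open vertices, and the least cost is $d_M$. We continue to call the leaves of a forest, and their pieces, gasket vertices.

**Lemma 5.4.** *Let $\mathcal F$ be either $T$ or a row, and suppose that $L$ is $r$-clean in $\mathcal F$. Let $\mathcal R$ be the row formed by the subtrees of consecutive exit nodes, none of them on the tail. When $\mathcal F=T$, we also allow $\mathcal R$ to be the cyclic row formed by all these subtrees.*

*There is a label-preserving homomorphism $\iota$ from the map of $\mathcal R$ to the map of $\mathcal F$, which is an isomorphism around every non-open vertex. In particular:*

*(a) Suppose that the open vertices from which a path of $\mathcal R$ takes a step are mapped to non-open vertices of degree less than $\lambda$. Then the image of the path can be followed in $\mathcal F$ at no greater cost.*

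*(b) A path of $\mathcal F$ which starts at the image of a non-open vertex lifts to $\mathcal R$ until the lift reaches an open vertex.*

When $\mathcal F=T$, we discard the unused part of the tail below the label of $x_\star$.

*Proof.* Let $\iota$ be the identity on the subtrees. Send the spike or tail node with label $L-i$ that follows $S_{i'}$ to the node $s^i(e_{i'})$ of $\mathcal F$.

Then $\iota$ commutes with $s$. This is clear for successors within a subtree or within a spike. A successor with label below $L-r$ is not affected by the nodes of $U_L$ or by the spikes, since these have labels at least $L-r$.

By (2.3), $\iota$ maps faces to faces, and it is injective on their corners. So the full cycle of corners around a non-open vertex is mapped onto the cycle of corners around its image. The two vertices therefore have the same state, which gives (b).

For (a), moving between the pieces of a gasket vertex costs at most $2X_v\le\deg v$. ∎

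**Lemma 5.5.** *Consider the paths which start at a vertex of $U_L$ with label above $L$, and stop on first reaching a gasket vertex with label at most $L$.*

*These paths and their costs are determined by the forest pruned at $L$, except for the identity of the endpoint. The endpoint is a piece of $[s^i(u)]$, where $u$ is an exit node or a node of $U_L$, and the pair $(u,i)$ is also determined by the pruned forest.*

*If $L$ is $r$-clean, the endpoint is joined by at most $2r+2$ gasket edges to the first exit node from $u$ on.*

*Proof.* For $u\in U_L$, the iterated successors with label above $L$ come before the next exit node. So they lie in $U_L$ and are not affected by pruning. For $u\notin U_L$, the iterated successors with label at least $L$ stay in the same subtree, because that subtree ends with the label $L$.

Hence all the edges and faces at a vertex of $U_L$ with label above $L$ come from nodes of $U_L$. This proves the first two claims.

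If $L$ is $r$-clean, the endpoint has label at least $L-r-1$, by (2.3). The successor chains from $u$ and from the next exit node meet at the label $L-r-1$. This proves the last claim. ∎

### 5.3 The time constant

For an integer $h$, put $r_h=\lfloor h^{0.9}\rfloor$ and $\lambda_h=\log^{10}h$. Form a row with these parameters from $2\lfloor h^{2.1}\rfloor+1$ independent copies of $T$. Let $\mathcal T_h$ be the least cost of a path from the middle root to a gasket vertex with label at most $-h$, capped at $h\lambda_h$.

**Proposition 5.6.** *There is $c_*\in[0,\infty)$ such that $\mathcal T_h/h\to c_*$ in $L^1$.*

*Proof.* Let $a_h=\mathbb E\mathcal T_h/h$. We will show that, for large $h$ and $h^{1.02}\le H\le h^{1.05}$,
$$\mathbb E\big[(\mathcal T_H/H-a_h)_+\big]\le h^{-0.005}.\tag{5.1}$$

This suffices. Indeed, (5.1) gives $a_H\le a_h+h^{-0.005}$. Since $1.02^2<1.05$, every $H\ge h^{1.02}$ can be reached from $h$ by a chain of such steps, and the total error along the chain tends to $0$ as $h\to\infty$. So $a_h$ converges to a finite limit $c_*$. Convergence of the means, together with (5.1), gives convergence in $L^1$.

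*Step 1: a good event.* We work in the row which defines $\mathcal T_H$. Put
$$J=\lfloor(H-r_H)/h\rfloor,\qquad L_j=-r_H-jh\quad(1\le j\le J).$$
Group the trees into consecutive blocks of $b=\lfloor H^{2.1}/(4J+8)\rfloor$ trees. We claim that, except with probability $h^{-0.4}$, the following hold.

1. Every $L_j$ is $r_h$-clean.
2. Every block has more than $h^{2.1}$ exit nodes at every level $L_j$.
3. Every non-open gasket vertex has degree at most $\log^7H$ after the fillings are inserted.

By Lemma 5.3(2), property (1) fails with probability at most $CJH^{2.1}r_h^{-3}=O(h^{-0.44})$. Property (2) follows from Lemma 5.3(3), because $b\ge cH^{1.1}h$ exceeds both $H^2$ and $h^{2.1}$ by a power of $h$.

For (3), the row has at most $H^{10}$ nodes before its tail, except with probability $O(H^{-2})$. The nodes $u$ with a given $[u]$ form a chain of last children, whose length has a geometric tail. The nodes with a given successor all have the same label, and they are not separated by any lower label. Given the past, each node of a tree has a first child with label one less with probability bounded below. So the number of these nodes also has a geometric tail, except at open vertices. Finally, the sizes of the outer polymers have exponential tails. A union bound gives (3).

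*Step 2: chaining.* From the middle root, follow successors down to the label $L_1$. The node reached is an exit node.

Suppose that we are at an exit node for $L_j$. Form a row with parameters $r_h,\lambda_h$ from its subtree and the $\lfloor h^{2.1}\rfloor$ subtrees on each side of it. Given the forest pruned at $L_j$, the passage cost $\mathcal T^{(j)}$ of this row is a copy of $\mathcal T_h$. Follow an optimal path, and then move to an exit node for $L_{j+1}$ as in Lemma 5.5. If the node $u$ in that lemma is on the tail of the small row, we use the last leaf before the tail instead.

By Lemma 5.5, both $\mathcal T^{(j)}$ and the new exit node are determined by the forest pruned at $L_{j+1}$. While (1) holds, these prunings are nested. Whether (1) and (2) hold at level $L_j$ is determined by the forest pruned at $L_j$. If they fail, we stop and complete the sequence with independent copies. The variables $\mathcal T^{(j)}$ are then i.i.d.

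By (2), each stage moves our position by at most two blocks. So we never come near the first block or the tail of the large row. The open vertices of the small row with labels above $L_{j+1}$ are therefore mapped to non-open vertices. By (3), Lemma 5.4(a) applies, and the cap in $\mathcal T^{(j)}$ is inactive.

Every gasket edge of the large row can be traversed at cost at most $\lambda_H$. On the good event, we conclude that
$$\mathcal T_H\le\lambda_H(r_H+3h)+\sum_{j=1}^{J-1}\Big(\mathcal T^{(j)}+\lambda_H(2r_h+3)\Big).$$
The sum of the $\mathcal T^{(j)}$ has mean at most $Ha_h$ and standard deviation at most $\sqrt J\,h\lambda_h$. Also $J\ge ch^{0.02}$, and $\mathcal T_H\le H\lambda_H$ off the good event. This proves (5.1). ∎

### 5.4 Proof of Proposition 5.1

Let $H=m^{1/4}$. Let $x_0$ be the vertex of the root of $T$, and put $\Delta=d_G(x_0,x_\star)=1-\min\ell$. We will show that, in probability under $\mathbb P_m$,
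$$d_M(x_0,x_\star)-c_*\Delta=o(H).\tag{5.2}$$

This implies the proposition. Indeed, given the unrooted configuration and its gasket, $x_\star$ is a uniform vertex and $x_0$ is an endpoint of an independent uniform edge. By Theorem 2.1, all balls of radius $\eta H$ contain a fraction of the vertices and edges which is bounded below in probability. So every pair of vertices is close to a pair that satisfies (5.2), and (4.5) extends the estimate to all pairs. The bound (4.5) also shows that $c_*>0$.

Fix a small $\eta>0$. There are constants $\rho,\eta',\Lambda_0>0$ such that, for large $m$, the following hold with probability at least $1-\eta$.

- **(G1)** We have $\Delta\le\Lambda_0H$, and Lemma 4.5(c) holds.
- **(G2)** No ball of $G$ of radius $\rho H$ separates two vertices at distance at least $\eta H$ from its centre.
- **(G3)** The fillings of the nodes with label at most $\min\ell+\eta H/2$ have total size at least $\eta'm$.

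Property (G2) follows from Theorem 2.1 by compactness, since the sphere has no cut point. For (G3), the ball of radius $\eta H/3$ around $x_\star$ contains a positive fraction of the edges. The faces have degree $O(\log^2m)$, and a face of degree $2k$ has a filling of size at least $k/2$.

We work on this event. Let $h=\lfloor\theta H\rfloor$, where $\theta\le\eta$ is small depending on $\rho$. Put $r=r_h$ and $\lambda=\lambda_h$. Call a level $L\in-h\mathbb N$ *admissible* if $\eta H\le|L|\le\Delta-\eta H$.

Only boundedly many levels can be admissible. So in Steps 1–3 we can fix $L$, and it is enough to make each error probability arbitrarily small.

*Step 1: the number of exit nodes.* Write $Y=Y_L$. We claim that, for an admissible level and large $\Lambda$, with high probability
$$H^2/\Lambda\le Y\le\Lambda H^2\quad\text{and $L$ is $r$-clean}.\tag{5.3}$$
Recall that $\mathbb P(N=m)\asymp H^{-6}$. By Lemma 5.3(1) and (4.3),
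$$\mathbb P(Y>\Lambda H^2,\ N=m)\le C(\Lambda H^2)^{-3}.$$

For the lower bound, stop each ancestral line at its first node whose label is $L$ or is at most $L-\eta H/3$. Let $Y^\circ\le Y$ and $Y'$ be the numbers of stopped nodes of these two kinds. By (G3), their subtrees have total size at least $\eta'm$. By (4.3) and Lemma 5.3, the $\mathbb P_m$-probability that in addition $Y<H^2/\Lambda$ is at most
$$C_{\eta'}\,\mathbb E\big[Y^\circ1_{Y^\circ<H^2/\Lambda}+Y'\big]\le C_{\eta'}\Big(\frac1{\Lambda\eta^2}+\frac1{\eta H}\Big).$$

Finally, the probability that $Y\ge H^2/\Lambda$, $N=m$ and $L$ is not $r$-clean is at most $Cr^{-3}\Lambda^2H^{-4}=o(H^{-6})$. This proves (5.3).

*Step 2: removing the conditioning.* Divide the cyclically ordered exit nodes into $J$ arcs of nearly equal size. Let $\mathcal B$ be an event which depends on the pruned tree, on the subtrees outside one given arc, and on independent randomness. Apply (4.3) to the omitted arc, and use $\mathbb P(Y\ge H^2/\Lambda)\le\Lambda/H^2$. This gives
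$$\mathbb P_m\big(\mathcal B,\ (5.3)\big)\le C\Lambda^3J^2\,\sup\mathbb P(\mathcal B\mid\text{pruned tree}),\tag{5.4}$$
where the supremum is over the pruned trees that satisfy (5.3). We use this bound twice.

First, let $g=\lceil(2\Lambda/J)^{1/2}H\rceil$, and call a subtree *deep* if it reaches the label $L-g$. By Lemma 5.3(1), a given arc contains more than $\log J$ deep subtrees with conditional probability $o(J^{-3})$. By (5.4), for large $J$, with high probability this happens for no arc.

Let $\mathcal C$ be the cyclic row of all the subtrees. Between two consecutive deep subtrees, the successor chains from all the roots meet at the label $L-g$. So any two roots in one arc are joined by at most $2\log J+2$ chains of length $g$. By Lemma 4.5(c), each chain costs at most $(r+2)\lambda+C(g+\log^2m)$. For large $J$, we conclude that
$$\text{any two roots in one arc are within }\eta h,\text{ both in }d_G\text{ and in the cost of }\mathcal C.\tag{5.5}$$

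Second, let $I\ne I'$ be two arcs. Take the subtrees outside $I'$, in order. Pad them on both sides with independent trees, so that the first root of $I$ is in the middle of a row of $2\lfloor h^{2.1}\rfloor+1$ trees. By Proposition 5.6 and (5.4), with probability tending to $1$,
$$\text{all these padded rows have passage cost in }[(c_*-\eta)h,\ (c_*+\eta)h].\tag{5.6}$$

*Step 3: passage costs in the cyclic row.* We claim that
$$\text{from each root of }\mathcal C,\text{ the least cost of reaching a label}\le L-h\text{ is within }2\eta h\text{ of }c_*h.\tag{5.7}$$

The vertex $x_0$ lies in $U_L$, so it is not the image of a non-open vertex of $\mathcal C$. By Lemma 5.4(b), every path of $G$ from $x_\star$ to $x_0$ therefore comes within distance $r+1$ of an exit node.

Let $o$ be the first root of an arc $I$. By (G2), some exit node $o'$ is at distance at least $\rho H/2$ from $o$. Let $I'$ be the arc of $o'$, and let $\mathcal R$ be the row of the subtrees outside $I'$. By (5.5), $I'\ne I$. Also by (5.5), the sides of $\mathcal R$, down to the label $L-h$, are mapped to within distance $3h$ of $o'$.

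By (4.5), if $\theta$ is small, every path of $\mathcal R$ from $o$ to these parts of the sides costs more than $(c_*+1)h$.

Away from its sides, $\mathcal R$ has the same local structure as $\mathcal C$ and as the padded row. This is because an edge or a face coming from outside can reach $\mathcal R$ only at the iterated successors of its first node. So the paths from $o$ of cost at most $(c_*+1)h$, stopped at a label at most $L-h$, are the same in all three rows. Now (5.6) and (5.5) give (5.7).

*Step 4: conclusion.* For the upper bound, follow successors from $x_0$ to the first admissible level, where we arrive at an exit node. By (5.7) and Lemmas 5.4(a) and 5.5, we can pass from any exit node of an admissible level to an exit node of the next one at cost at most
$$(c_*+2\eta)h+(2r+3)\lambda.$$
From the last admissible level, follow successors to $x_\star$. By (4.5), the first and last portions cost $O(\eta H)$.

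For the lower bound, take any path of $M$ from $x_0$ to $x_\star$. Let $\tau_L$ be the first time it visits a gasket vertex with label at most $L$, where $L$ is admissible. Since $L$ is $r$-clean, at time $\tau_{L-h}$ the path is at the image of a non-open vertex of $\mathcal C$.

Lift the path backwards from this time, using Lemma 5.4(b), until the lift reaches an open vertex. That vertex has label at most $L$, so it is visited no earlier than $\tau_L$. It can be reached from a root of $\mathcal C$ at cost at most $(r+1)\lambda$. By (5.7),
$$\tau_{L-h}-\tau_L\ge(c_*-2\eta)h-(r+2)\lambda .$$

Summing over the admissible levels, we obtain
$$|d_M(x_0,x_\star)-c_*\Delta|\le C\eta(\Delta+H)$$
with probability at least $1-2\eta$, where $C$ does not depend on $\eta$. Since $\Delta/H$ is tight, this proves (5.2) and Proposition 5.1. ∎

## 6 Transferring to a fixed number of faces

It remains to replace the conditioning on $N=|Q|$ by the conditioning on $N'=|M|$. We now restore the optional chords. Put $a=1+\alpha$ and $m=\lfloor n/a\rfloor$. By Lemma 4.5(a), on $\{N'=n\}$ we overwhelmingly have
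$$|N-m|\le2\sqrt n\log^2n.\tag{6.1}$$

**Lemma 6.1.** *We have*
$$\mathbb U(N'=n,\ \text{no gasket is regular})=o(n^{-7/2}),\qquad\mathbb P(N'=n,\ G\text{ is not regular})=o(n^{-3/2}).$$

*Proof.* Condition on $(Q,A)$ and the data of the polymers. The optional chords at the unrevealed vertices are then independent Bernoulli variables. By Lemma 4.5(b), there are overwhelmingly at least $cn$ such vertices. So the conditional probability that $N'=n$ is $O(n^{-1/2})$.

Regularity does not depend on these chords. Summing Proposition 4.4 over the window (6.1) gives the bounds $O(n^{-3.7}\log^2n)$ and $O(n^{-1.8}\log^2n)$. ∎

**Proposition 6.2.** *We have $\mathbb P(N'=n)\sim a^{-1}\mathbb P(N=m)$. Moreover, $\mathbb P(\,\cdot\mid N'=n)$ and $\mathbb P_m$ can be coupled so that, with probability tending to $1$, the trees agree, all the fillings but one agree, and the exceptional filling has a fixed perimeter.*

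Here the fillings include their corner variables. Assuming this proposition, we prove the main theorem.

*Proof of Theorem 1.1.* On a regular gasket satisfying (6.1), the factor $|\mathcal EG||\mathcal VG|$ in (4.1) is asymptotic to $m^2/(\mu^2R_c)$. By Lemma 6.1 and Proposition 6.2, the laws of $M$ under $\mathbb U(\,\cdot\mid N'=n)$ and under $\mathbb P(\,\cdot\mid N'=n)$ are therefore within $o(1)$ in total variation. By Lemma 3.1, the same is true of the law of $M_n$.

Now use the coupling of Proposition 6.2. The two quadrangulations differ only in optional chords, in one filling, and in the splitting of the boundedly many vertices around that filling. By Lemma 4.5(c), a path can be rerouted around the filling at cost $O(\log^2n)$. So the two metrics differ by $O(\log^2n)$ on the common gasket.

By Lemma 4.5(c) and (d), every vertex of either map is within distance $o(n^{1/4})$ of this gasket. The two maps are thus at Gromov–Hausdorff distance $o(n^{1/4})$ in probability. The theorem follows from Corollary 5.2. ∎

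*Proof of Proposition 6.2.* The idea is to let one filling, of size much larger than $\sqrt n$, absorb the fluctuations of $X$.

*Step 1: a perimeter with a heavy tail.* There is $k_0$ such that
$$t_c^l\,[t^l]q_{k_0}\sim c\,l^{-5/2}\qquad\text{with }c>0 .\tag{6.2}$$
By Proposition 4.3(3), this expansion holds for every $k$ with some $c\ge0$, so we only need a lower bound.

Mark a single vertex in the middle of a long tube of circumference four. This gives a polymer of positive weight which has two faces containing legs. By rooting at a free edge, (4.1), (4.2) and Proposition 4.4 give $t_c^l[t^l]W_1\ge cl^{-5/2}$. Attaching pendant edges to the boundary shows that $[t^l]W_p\ge[t^l]W_1$ for $p\ge1$. Now (3.4) gives (6.2).

Call a node *medium* if it has $k_0$ children and the size of its filling lies in $\mathcal I=[n^{0.6},2n^{0.6}]$. By (6.2) and Chernoff's bound, there are overwhelmingly $O(n^{0.1})$ medium nodes when $N\le n$. If $G$ is regular and (6.1) holds, their number is overwhelmingly $(c_1+o(1))n^{0.1}$, for a constant $c_1>0$.

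*Step 2: distinguishing a node.* Let $\mathbb P^\bullet$ be the measure obtained from $\mathbb P$ by distinguishing a node with $k_0$ children, with counting measure. Let $F$ be the filling of this node. Let $\Xi$ consist of the tree, the distinguished node and all the other fillings. Under $\mathbb P^\bullet$, the filling $F$ is independent of $\Xi$. Write $g(l)$ for the probability that $|F|=l$.

By Step 1, Proposition 4.4 and Lemma 6.1, it suffices to show that the $\Xi$-marginals of
$$\mathbb P^\bullet(\,\cdot\,;\ N'=n,\ |F|\in\mathcal I)\qquad\text{and}\qquad a^{-1}\,\mathbb P^\bullet(\,\cdot\,;\ N=m,\ |F|\in\mathcal I)\tag{6.3}$$
differ by $o(n^{0.1-3/2})$ in total variation. We may restrict to $|\mathcal VG|\ge cn$, since this holds for regular gaskets.

Let $N_\Xi$ be the total size of the other fillings. Then $N=N_\Xi+|F|$, and we can write
$$N'=N'_\Xi+|F|+X(F)+\beta+Z .$$
The terms are as follows.

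- $X(F)$ counts the chords at the interior vertices of $F$.
- $\beta$ counts the parallel chords at the vertices of the distinguished face.
- $Z$ is the centred number of optional chords at the vertices of $G$. It is a centred binomial variable with $|\mathcal VG|\asymp n$ trials, independent of $F$ given $\Xi$.
- $N'_\Xi$ is a function of $\Xi$.

Apply Lemma 4.5(a) and (c), after completing $F$ or $\Xi$ with a fixed filling. For $|F|\in\mathcal I$, we get overwhelmingly
$$\beta\le C\log^2n,\qquad\big|X(F)-\alpha|F|\big|\le n^{0.4},\qquad|N'_\Xi-aN_\Xi|\le n^{0.54}.$$

*Step 3: comparison of densities.* Put $l_0=m-N_\Xi$ and $l_1=(n-N'_\Xi)/a$, so that $|l_0-l_1|\le n^{0.54}+1$.

Given $\Xi$, the second measure in (6.3) has density $a^{-1}g(l_0)1_{l_0\in\mathcal I}$. Up to negligible terms, the first has density
$$\sum_{l\in\mathcal I}g(l)\,\mathbb P\big(Z=a(l_1-l)+O(n^{0.4})\big),$$
where the error term is independent of $Z$.

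The standard deviation of $Z$ is of order $\sqrt n$, which is much larger than $n^{0.4}$ and much smaller than $n^{0.6}$. By the local central limit theorem and (6.2), there are three cases.

- If $l_0$ lies in $\mathcal I$ at distance more than $n^{0.55}$ from its endpoints, the first density is $(1+o(1))\,a^{-1}g(l_0)$.
- If $l_0$ is at distance more than $n^{0.55}$ from $\mathcal I$, the first density is negligible.
- For the remaining $O(n^{0.55})$ values of $l_0$, both densities are $O(n^{-1.5})$.

Completing $\Xi$ with a fixed filling and using (4.2) gives $\mathbb P^\bullet(N_\Xi=j)\le Cn^{-1/2}$ for $j\sim m$. So the last case contributes $O(n^{0.55-0.5-1.5})=o(n^{-1.4})$. This proves the comparison (6.3), and with it the proposition. ∎
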